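\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Main}[Thm]{Main Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\newtheorem{Not}[Thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\ov}{\overline}
\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
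\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ss}{Ss}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[The number of tame local systems]
{The leading term of the number of tame local systems on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deligne's conjecture on the leading term of the number of Frobenius-fixed irreducible $\ell$-adic local systems with prescribed tame local monodromies, in every rank, genus and characteristic. It follows that the tame Deligne--Simpson problem has the same answer over large finite fields as over $\B{C}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k=\B{F}_q$, and let $S\subset X$ be a reduced divisor of degree $r$. At each geometric point $s$ of $S$ fix a tame $n$-dimensional $\ell$-adic representation $R_s$ of the inertia group, so that the family $R=(R_s)$ is preserved by Frobenius. Then Frobenius permutes the irreducible $\ell$-adic local systems on $(X\smallsetminus S)\otimes\ov{k}$ with local monodromies $R_s$. Its $m$-th power has a finite number $N_m(R)$ of fixed points.

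The family $R$ also defines conjugacy classes $C_s\subset GL_n(\B{C})$. The irreducible complex local systems with these monodromies on an $r$-punctured surface of genus $g$ form a smooth variety. It is either empty or of dimension $2d(R)$, where
\[
d(R)=1+(g-1)n^2+\tfrac12\sum_s\dim C_s .
\]
Deligne conjectured (\cite[2.15]{De2}) that $N_m(R)$ behaves like the number of points of a variety. Part (iii) of his conjecture predicts that the leading term is $q^{m\,d(R)}$, as for a geometrically irreducible variety of half the complex dimension.

This leading term was known when $S$ is empty (Drinfeld \cite{Dr} for $n=2$, Yu \cite{Yu1} in general), for principal unipotent monodromy at two or more points (Deligne--Flicker \cite{DF}), and for $n=2$ in odd characteristic (\cite{Yu3}). It was also known for semisimple monodromies in general position which are split (Arinkin, see \cite[3.5]{De2} and \cite{Me}) or regular (\cite{Yu2}).

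Here we establish it for all tame $R$. We show that $N_m(R)=q^{m\,d(R)}(1+O(q^{-m/2}))$ whenever the complex variety is non-empty, with a constant depending only on $n$, $g$ and $r$. In particular, for large $q$ every solution of the complex existence problem has a counterpart over $\B{F}_q$. This does not follow from specialization, which gives only the opposite implication.

The method comes from the work of Kazhdan and Varshavsky \cite{KV} on endoscopy for $p$-adic groups. They use the Jordan decomposition to write a Deligne--Lusztig character as a sum over embeddings of a torus into a centralizer. They then move the unipotent part to the Lie algebra, where the Springer hypothesis identifies it with the Fourier transform of a regular semisimple orbit. We apply these two steps to automorphisms of vector bundles, with Serre duality in the place of Waldspurger's theorem. An alternating sum over centralizers removes all dependence on the eigenvalues of $R$, and what remains counts Higgs bundles with generic residues. A uniform bound for Eisenstein series shows that this count differs from $N_m(R)$ by at most a constant times the number of degenerate local systems. The latter is estimated by induction.

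The Springer hypothesis was first applied to Deligne's problem by Yu \cite{Yu2}, through the trace formula, in the regular generic case. M\"obius sums over centralizers and sign-isotypic parts of cohomology were used for quiver varieties by Hausel, Letellier and Rodriguez-Villegas \cite{HLV1,HLV3}; see also \cite{Le2} for bundles on $\B{P}^1$ and \cite{Sc} for non-generic multiplicities. We rely on Mellit's count of parabolic bundles \cite{Me}. For $g=0$ we also rely on the solution of the complex Deligne--Simpson problem, completed in the independent preprints \cite{CBH,Sh}.

\vskip 4truept
\centerline{\bf Notation and Conventions.}
\vskip 4truept

We fix a prime $\ell\nmid q$, an isomorphism $\ov{\B{Q}}_\ell\cong\B{C}$, and a nontrivial additive character $\psi$ of $k$. We write $k_m\subset\ov{k}$ for the extension of degree $m$, $\ph$ for Frobenius, $\omega$ for the canonical bundle of $X$, and $\ov{S}$ for $S(\ov{k})$. The function field of $X$ is $F$, its ring of adeles is $\B{A}$, and $K=\prod_vK_v$ is the standard maximal compact subgroup of $GL_n(\B{A})$.

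The words ``bounded'' and ``large'', and the symbol $O(\cdot)$, refer to constants depending only on $n$, $g$ and $r$.

An \'etale algebra is a finite product of finite extensions of $k$. For such an algebra $B$, let $\mu(B)$ be the value at $(k,B)$ of the M\"obius function of the lattice of unital subalgebras of $B$. The transpose of a partition $\la$ is $\la^t$.

\section{Statement of the Main result}

\begin{Emp}
The tame inertia group at each $s\in\ov{S}$ is $I=\varprojlim k_m^\times$. A {\em datum} of rank $n$ is a family $R=(R_s)_{s\in\ov{S}}$ of quasi-unipotent $n$-dimensional $\ell$-adic representations of $I$. For a character $\chi$ of $I$, let $\la_{s,\chi}$ be the partition formed by the sizes of the Jordan blocks of $R_s$ with eigenvalue $\chi$. We say that $R$ is {\em defined over $k$} if $\ph^*R_{\ph s}\cong R_s$ for all $s$, that is, $\la_{\ph s,\chi}=\la_{s,\chi^q}$. Every datum is defined over some $k_m$.

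Let $C_s$ be the conjugacy class of the image under $R_s$ of a fixed topological generator of $I$. We write $R'\le R$ if $C'_s\subset\ov{C_s}$ for all $s$.
\end{Emp}

\begin{Not}
a) Let $\Ss(R)$ be the set of isomorphism classes of tame semisimple $\ov{\B{Q}}_\ell$-local systems on $(X\smallsetminus S)\otimes\ov{k}$ whose local monodromies form a datum $R'\le R$. Let $\Irr(R)$ be the subset of irreducible ones with $R'=R$, and put $\partial(R):=\Ss(R)\smallsetminus\Irr(R)$.

b) For $R$ defined over $k$, put $N_m(R):=|\Irr(R)^{\ph^m}|$ and $N(R):=N_1(R)$.
\end{Not}

\begin{Def}
A datum $R$ is {\em solvable} if the equation
\begin{equation}\label{E:rel}
\prod_{i=1}^g[a_i,b_i]\prod_{s\in\ov{S}}x_s=1,\qquad a_i,b_i\in GL_n(\B{C}),\quad x_s\in C_s,
\end{equation}
has a solution acting irreducibly on $\B{C}^n$.
\end{Def}

\begin{Emp}\label{E:spec}
Solvability does not depend on the ordering of $\ov{S}$. Nor does it depend on the generator of $I$, since a change of generator moves the $C_s$ by an automorphism of $\B{C}$. By Grothendieck's specialization theorem (\cite[XIII, 2.12]{SGA}), the fundamental group of the punctured surface maps with dense image to the tame fundamental group, compatibly with inertia. So $\Irr(R)$ is empty unless $R$ is solvable.
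\end{Emp}

\begin{Thm}\label{T:exist}
A datum $R$ is solvable if and only if $\Irr(R)\neq\emptyset$. If $R$ is solvable and defined over $k$, and $q$ is large, then $N(R)>0$.
\end{Thm}

\begin{Main}
There is a constant $C=C(n,g,r)$ such that for all $k,\ell,X,S$ and every solvable datum $R$ of rank $n$ defined over $k$,
\[
|N(R)-q^{d(R)}|\le C\,q^{d(R)-1/2}.
\]
For $g=0$ the right hand side can be replaced by $C\,q^{d(R)-1}$.
\end{Main}

\begin{Rem}
a) The Main Theorem applies over each $k_m$, and with \ref{E:spec} it implies Theorem \ref{T:exist}. It also implies that in any expression $N_m(R)=\sum_ic_i\beta_i^m$ with distinct $\beta_i$ and nonzero $c_i$, one term is $q^{m\,d(R)}$ and the others have $|\beta_i|\le q^{d(R)-1/2}$. The proof does not presuppose such an expression.

b) By the Langlands correspondence, Theorem \ref{T:exist} produces cuspidal automorphic representations with prescribed tame inertial types at all places, with no auxiliary place. For $g=d(R)=0$, the existence of the local system goes back to Katz \cite{Kat}.

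c) We do not treat wild ramification, or Deligne's prediction about Euler characteristics.
\end{Rem}

\begin{Emp}
Adding to $S$ a point with trivial monodromy changes neither $\Irr(R)$, nor $d(R)$, nor solvability. By the Weil bound, $X$ has three closed points of bounded degree. {\em So we may and will assume that $r\ge3$.}
\end{Emp}

\section{Ingredients of the proof}

\subsection{Jordan decomposition and the Springer hypothesis}

Let $\C{O}_S=\prod_{v\in S}k_v$ be the algebra of functions on $S$, and $V$ a free $\C{O}_S$-module of rank $n$. Put $G:=\Aut V\cong\prod_vGL_n(k_v)$. Let $A$ be an \'etale $\C{O}_S$-algebra, free of rank $n$, and $\theta$ a character of $A^\times$.

\begin{Not}
Let $B\subset\End V$ be an \'etale $k$-subalgebra, and $G_B$ its centralizer in $G$. A homomorphism of $k$-algebras $b:B\to A$ is {\em admissible} if $A\cong V$ as $B\otimes\C{O}_S$-modules. Such a $b$ is injective, and it realizes $A^\times$ as a maximal torus of $G_B$, up to conjugacy. Let $\rho_{b,\theta}$ be the corresponding Deligne--Lusztig virtual character of $G_B$. Its restriction $Q_b$ to unipotent elements does not depend on $\theta$.

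For $B=k$ we write $\rho_{A,\theta}$. The sign of its degree is $\ep(A)=(-1)^{n|S|-a}$, where $|S|$ is the number of closed points of $S$, and $a$ is the number of simple factors of $A$.
\end{Not}

If $\gamma=\delta u$ is the Jordan decomposition of $\gamma\in G_B$, then \cite[Thm. 4.2]{DL} reads
\begin{equation}\label{E:DL}
\rho_{b,\theta}(\gamma)=\sum_{b'}\theta(b'(\delta))\,Q_{b'}(u),
\end{equation}
where $b'$ runs over the admissible extensions of $b$ to $B[\delta]$. Indeed, these correspond to the elements of $A^\times$ which are $G_B$-conjugate to $\delta$. This is the finite form of the reduction formula of \cite[\S4.3]{KV}.

The next result is due to Springer and Kazhdan \cite{Ka} in large characteristic. For general linear groups it holds in every characteristic (\cite[Thm. 7.3.3]{Le1}; see also \cite[\S2]{HLV1}).

\begin{Thm}\label{T:Spr}
Suppose that $t$ generates $A$ over $\C{O}_S$, and let $\Omega_t\subset\End V$ be the set of elements with the same characteristic polynomial as $t$. Let $x=y+z\in\End V$, where $y$ is semisimple, $z$ is nilpotent and $yz=zy$. Then
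\[
\sum_{\xi\in\Omega_t}\psi(\Tr_k(x\xi))=\ep(A)\,q^{rn(n-1)/2}\sum_{b}\psi\bigl(\Tr_{A/k}(t\,b(y))\bigr)\,Q_b(1+z),
\]
where $b$ runs over the admissible homomorphisms $k[y]\to A$.
\end{Thm}

\subsection{The Langlands correspondence}

\begin{Not}\label{N:tau}
Let $R$ be defined over $k$.

a) Let $\Sigma$ be the set of boxes of all the Young diagrams $\la_{s,\chi}$. It has $n$ elements over each $s\in\ov{S}$. We let $\ph$ act on $\Sigma$ by carrying the diagram at $(s,\chi)$ identically to the one at $(\ph s,\chi^{1/q})$. Let $W$ be the group of permutations of $\Sigma$ preserving each fiber over $\ov{S}$, and $W_R$ the subgroup preserving each column.

b) For $w\in W$, let $A_w$ be the algebra of functions $a:\Sigma\to\ov{k}$ with $a(w\ph\sigma)=a(\sigma)^q$. It is \'etale of rank $n$ over $\C{O}_S$, and $\ep(A_w)=\sgn(w)\ep(A_1)$.

c) Let $w\in W_R$. If $\sigma$ lies in a cycle of $w\ph$ of length $f$, then its character $\chi_\sigma$ factors through $k_f^\times$. Define $\theta_w(a):=\prod_\sigma\chi_\sigma(a(\sigma))$, with one $\sigma$ from each cycle. The character $\theta_w$ of $A_w^\times$ is trivial on $k^\times$ if and only if $\prod_s\det R_s=1$. This holds when $R$ is solvable.

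d) Put
\[
\tau_R:=\frac{\ep(A_1)}{|W_R|}\sum_{w\in W_R}\rho_{A_w,\theta_w}.
\]
We regard $\tau_R$ also as a function on $K$.
\end{Not}

\begin{Emp}
Let $\pi=(\pi_1,\dots,\pi_a)$ be a tuple of unitary cuspidal automorphic representations of groups $GL_{n_i}(\B{A})$ with $\sum n_i=n$, and let $I(\pi)$ be the induced representation of $GL_n(\B{A})$. Lafforgue attaches to each $\pi_i$ an irreducible sheaf, compatibly with the local correspondence (\cite[VI.9 and VII.5]{La}). Let $\C{L}_\pi$ be the pullback to $\ov{k}$ of the sum of these sheaves.

Over $\ov{k}$, an irreducible Weil sheaf becomes the sum of a Frobenius orbit of irreducible local systems, and this orbit determines it up to twist. Hence $\pi\mapsto\C{L}_\pi$ identifies tuples, up to order and twists by characters $z^{\deg}$, with Frobenius-fixed semisimple local systems.
\end{Emp}

\begin{Lem}\label{L:type}
The function $\tau_R$ is the character of a representation. The dimension of $\Hom_K(\tau_R,I(\pi))$ is bounded. It is zero unless $\C{L}_\pi\in\Ss(R)$, and it is one if $\C{L}_\pi\in\Irr(R)$.
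\end{Lem}

\begin{proof}
The question is local, and is clear outside $S$. Let $s$ lie over $v\in S$. By Green's theory (\cite[Ch. IV]{Mac}, \cite{LS}), the sum over $j$ of the character groups of $GL_j(k_v)$, with parabolic induction as product, is isometric to a tensor product of rings of symmetric functions. There is one factor for each cuspidal representation $\ov{\sigma}$, that is, for each finite orbit of $\chi\mapsto\chi^{|k_v|}$. Normalize the isometry so that the generic constituent of $\ov{\sigma}^{\times j}$ goes to $h_j$. Then Deligne--Lusztig characters, multiplied by the signs of their degrees, go to products of power sums. So the $v$-factor of $\tau_R$ goes to $\bigotimes e_{\la^t_{s,\chi}}$, and it is a true character.

The representation $I(\pi)_v$ is induced from generalized Steinberg representations $\St_j(\sigma)$. Taking invariants under the first congruence subgroup commutes with induction. It kills $\St_j(\sigma)$ unless $\sigma$ has depth zero, and then it gives the generic constituent of $\ov{\sigma}^{\times j}$ (\cite{SZ}). Moreover, $\sigma$ has depth zero exactly when its parameter is tame, and the orbit of $\ov{\sigma}$ is the restriction of this parameter to $I$ (\cite{BH}; we normalize class field theory accordingly).

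Thus the invariants of $I(\pi)_v$ vanish unless $\C{L}_\pi$ is tame at $s$. In the tame case they go to $\bigotimes h_{\kappa_{s,\chi}}$, where $\kappa_{s,\chi}$ are the Jordan types of $\C{L}_\pi$. Finally, $\langle e_{\la^t},h_\kappa\rangle$ vanishes unless $\kappa\le\la$, and equals one for $\kappa=\la$ (\cite[I.6]{Mac}).
\end{proof}

\subsection{Complex character varieties}

Replace each $C_s$ by a semisimple class whose eigenvalue multiplicities are the lengths of the columns of $\Sigma$ over $s$, with eigenvalues generic in the sense of \cite[\S2.1]{HLV1}. The solutions of (\ref{E:rel}) for these classes, modulo conjugation, form a smooth variety, empty or of dimension $2d(R)$. Let $b_j(R)$ be its Betti numbers. By \cite{HLV2}, we have $b_0(R)\le1$.

If $\ov{S}\subset X(k)$, a {\em parabolic bundle of type $R$} is a vector bundle with a flag in the fiber at each $s$, whose graded pieces have the same column lengths as their dimensions, in a fixed order. We use the following result of Mellit (\cite[\S7]{Me}).

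\begin{Thm}\label{T:Mel}
There is a Laurent polynomial $P$, depending only on $g$ and the column lengths, with the following properties.

$(i)$ Suppose that $\ov{S}\subset X(k)$, and let $\alpha_i,q/\alpha_i$ $(1\le i\le g)$ be the Frobenius eigenvalues of $X$. Then the number of absolutely indecomposable parabolic bundles of type $R$ and any given degree is $P(q,\alpha_1,\dots,\alpha_g)$.

$(ii)$ $P(u^2,u,\dots,u)=\sum_j(-1)^jb_j(R)\,u^{2d(R)-j}$.
\end{Thm}

\begin{Emp}
Suppose that $g=0$. Choose $\xi_{s,1},\dots,\xi_{s,l_s}\in\B{C}^\times$ such that $\prod_j(x-\xi_{s,j})=0$ for $x\in C_s$. Consider the star-shaped graph with central vertex $0$ and legs $(s,1),\dots,(s,l_s-1)$. For a vector $\beta$ of its root lattice, put $\beta_{s,0}=\beta_0$ and $\beta_{s,l_s}=0$. Put $\xi^\beta:=\prod\xi_{s,j}^{\beta_{s,j-1}-\beta_{s,j}}$, and let $d(\beta)$ be one minus the Tits form of $\beta$.

Define $\beta(R)$ by $\beta_0=n$ and $\beta_{s,j}=\rk\prod_{i\le j}(x-\xi_{s,i})$ for $x\in C_s$. The nonzero differences $\beta_{s,j-1}-\beta_{s,j}$ are the column lengths, so $d(\beta(R))=d(R)$. The following criterion was conjectured in \cite{CB}. Its sufficiency is proved in \cite{CBS}, and its necessity in \cite{CBH,Sh}.
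\end{Emp}

\begin{Thm}\label{T:DS}
For $g=0$, a datum $R$ is solvable if and only if $\beta=\beta(R)$ is a positive root, $\xi^\beta=1$, and $d(\beta)>\sum_id(\beta^i)$ for every decomposition $\beta=\sum_i\beta^i$ into two or more positive roots with $\xi^{\beta^i}=1$.
\end{Thm}

\begin{Lem}\label{L:ineq}
Let $g$ be arbitrary, and let $R$ be solvable.

a) We have $b_0(R)=1$.

b) Let $\C{L}_1\oplus\dots\oplus\C{L}_a\in\partial(R)$, where $\C{L}_i\in\Irr(R_i)$. Then $\sum_id(R_i)\le d(R)-1$.
\end{Lem}

\begin{proof}
a) We need a solution of (\ref{E:rel}) for the generic classes. For $g\ge1$ it exists because every element of $SL_n(\B{C})$ is a commutator. For $g=0$ it exists because $\beta(R)$ is a root (\cite{CB}).

b) If $a=1$, then $R_1<R$, and the assertion is clear. Let $a\ge2$. By \ref{E:spec}, each $R_i$ is solvable. Let $n_i$ be its rank and $x_{s,i}$ a representative of its class at $s$. Then $x_s:=\bigoplus_ix_{s,i}$ lies in $\ov{C_s}$.

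Suppose that $g=0$. Order the $\xi_{s,j}$ so that equal ones are adjacent, and use them also for the $R_i$. The vector $\beta(R)-\sum_i\beta(R_i)$ is non-negative, and it is supported on vertices $(s,j)$ with $\xi_{s,j}=\xi_{s,j+1}$. The corresponding simple roots $\beta$ satisfy $\xi^\beta=1$ and $d(\beta)=0$. So Theorem \ref{T:DS} gives the inequality.

Suppose that $g\ge1$. Let $e_{s,ij}$ be the rank of the map $f\mapsto x_{s,i}f-fx_{s,j}$, and $C'_s$ the class of $x_s$. Then
\[
d(R)-\sum_id(R_i)=1-a+(2g-2)\sum_{i<j}n_in_j+\sum_s\delta_s,
\]
where $\delta_s=\frac12(\dim C_s-\dim C'_s)+\sum_{i<j}e_{s,ij}\ge0$. This is positive for $g\ge2$.

Let $g=1$. If all $C_s$ were scalar, then both $n$ and $n_1<n$ would equal the order of their product. So some $C_s$ is not scalar. We claim that $\delta_s\ge a-1$ for each such $s$. If $x_s$ is scalar, then $\delta_s=\frac12\dim C_s\ge n-1$. Otherwise, the graph with edges $\{ij:e_{s,ij}>0\}$ is connected, because $e_{s,ij}=0$ only when $x_{s,i}$ and $x_{s,j}$ are the same scalar. This proves the claim.

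It remains to exclude the case where exactly one $C_s$ is not scalar and $\delta_s=a-1$. Absorb the other classes into $C_s$, so that $\det x_{s,i}=1$ for all $i$. We show that $\rk(x-1)=1$ for $x\in C_s$.

If $x_s$ is scalar, then $a=n$ and $x_s=1$. So $C_s$ is unipotent of dimension $2n-2$, as required. Otherwise $x_s\in C_s$, and all $e_{s,ij}\le1$. Two non-scalar operators give $e_{s,ij}\ge2$, as one sees by passing to two-dimensional non-scalar subquotients. Hence on each edge one operator, say $x_{s,j}$, is a scalar $c$, and $n_j\rk(x_{s,i}-c)=1$. Thus $n_j=1$, $c=1$, and $x_{s,i}$ is a transvection. The vertex $i$ is then joined to all the others, so $\rk(x_s-1)=1$.

An irreducible solution of (\ref{E:rel}) therefore has $\rk(a_1b_1-b_1a_1)=1$. But two such matrices have a common eigenvector (\cite{Laf}), which is a contradiction.
\end{proof}

\subsection{Higgs bundles with generic residues}

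\begin{Not}\label{N:Higgs}
a) Let $\ft$ be the space of functions $t:\Sigma\to\ov{k}$ with sum zero. Call $t$ {\em generic} if it is injective and its sum over each non-empty proper subset of $\Sigma$ is nonzero. Since $|\Sigma|\ge3$, this excludes a bounded number of hyperplanes. So for large $q$, every $A_w$ contains a generic element of $\ft$.

b) Let $M$ be the moduli space of stable pairs $(E,\Phi)$, where $E$ has rank $n$ and degree $1$, and $\Phi:E\to E\otimes\omega(S)$. It is quasi-projective, and its Hitchin map is proper (\cite{Ni}).

c) Let $\fc$ be the space of families, indexed by $\ov{S}$, of monic polynomials of degree $n$ whose roots have total sum zero. The characteristic polynomials of the residues define a map $p:M\to\fc$. Let $M_t$ be its fiber over the image of $t\in\ft$. It is defined over $k$ if $t\in A_w$.
\end{Not}

By the residue theorem, a pair $(E,\Phi)$ whose residues have generic eigenvalues has no nonzero proper invariant subbundle over $\ov{k}$. So it is automatically stable, and its automorphisms are scalars. The proof of the next lemma follows \cite{CBV} and \cite[App. B]{HLV1}.

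\begin{Lem}\label{L:pure}
For generic $t$, the group $H^i_c(M_t\otimes\ov{k},\ov{\B{Q}}_\ell)$ is pure of weight $i$.
\end{Lem}

\begin{proof}
We may enlarge $k$. Let $\widetilde{M}$ classify points of $M$ together with a full flag at each $s\in\ov{S}$, preserved by the residue. It is proper over $M$. It maps to $\ft$, with fiber $M_t$ over our $t$.

The map $\widetilde{M}\to\ft$ is smooth. Indeed, let $\C{P}$ be the sheaf of endomorphisms of $E$ preserving the flags. The obstruction to lifting a point over a given infinitesimal deformation in $\ft$ lies in $\B{H}^2$ of the complex $[\Phi,\cdot]:\C{P}\to\C{P}^\vee\otimes\omega$. This group is dual to $\B{H}^0$, which consists of scalars. So the trace identifies it with $H^1(X,\omega)$. The obstruction then becomes the sum of the prescribed eigenvalues, which is zero.

Let $Y\subset\widetilde{M}$ be the preimage of the line through $t$, and $Y_0$ the preimage of $0$. Both are smooth. Both are proper over the Hitchin base, equivariantly for the action of $\B{G}_m$ which contracts this base to the origin. Hence their cohomology is that of the proper fibers over the origin, and their $H^i$ have weights at most $i$ (\cite{De1}).

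By the Gysin sequence, $H^{i+1}(Y\smallsetminus Y_0)$ has weights at most $i+2$. Since $Y\smallsetminus Y_0\cong M_t\times\B{G}_m$, this group contains $H^i(M_t)(-1)$. So $H^i(M_t)$ has weights at most $i$. As $M_t$ is smooth, $H^i(M_t)$ is pure, and Poincar\'e duality finishes the proof.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Passage to vector bundles}

\begin{Not}
a) For a vector bundle $E$ of rank $n$ on $X$, we take $V=E|_S$ in \S3.1, so that $\Aut E$ acts on $\tau_R$. For a finite set $\C{U}$ of isomorphism classes of such bundles, put
\[
D_R(\C{U}):=\sum_{E\in\C{U}}\dim\tau_R^{\Aut E}.
\]

b) Call $\C{U}$ {\em bounded} if its members have the same degree and bounded Harder--Narasimhan slopes. An example is the set $\C{U}_0$ of bundles of degree $1$ whose consecutive slopes differ by at most $2g-2+r$.
\end{Not}

\begin{Emp}\label{E:supp}
A bundle $E\notin\C{U}_0$ of degree $1$ has a nonzero proper subbundle $E'$ with $\Hom(E',(E/E')\otimes\omega(S))=0$. Every $\Phi$ preserves $E'$, so $E$ carries no $\Phi$ with generic residues. By Serre duality, $\Ext^1(E/E',E'(-S))=0$. So at $E$ an automorphic function of level $S$ coincides with one of its constant terms. In particular, cusp forms of level $S$ vanish there.
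\end{Emp}

\begin{Prop}\label{P:spec}
Let $R$ be defined over $k$.

a) If $\C{U}$ is bounded, then $D_R(\C{U})\le N(R)+O(|\partial(R)^\ph|)$.

b) We have $D_R(\C{U}_0)\ge N(R)$.
\end{Prop}

\begin{proof}
The number $D_R(\C{U})$ is the dimension of the space $\C{A}$ of $K$-maps from $\tau_R$ to functions on the preimage of $\C{U}$ in $GL_n(F)\backslash GL_n(\B{A})$.

a) For a tuple $\pi$, let $\C{A}_\pi\subset\C{A}$ be spanned by the restrictions of the Eisenstein series $\Eis(f,z)$. Here $f\in\Hom_K(\tau_R,I(\pi))$, and $z\in(\B{C}^\times)^a$ lies in the domain of convergence. For $a=1$ these are twists of cusp forms. A compactly supported function orthogonal to all cuspidal Eisenstein series is zero (\cite[II.1.12]{MW}). So the $\C{A}_\pi$ span $\C{A}$.

The space $\C{A}_\pi$ is unchanged by twists of $\pi$. By Lemma \ref{L:type}, it vanishes unless $\C{L}_\pi\in\Ss(R)$, and it has dimension at most one if $\C{L}_\pi\in\Irr(R)$. In all cases its dimension is bounded, as we show in the Appendix. This proves a).

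b) Fix an idele of degree one. For each $\C{L}\in\Irr(R)^\ph$, choose a corresponding cuspidal representation whose central character is trivial on this idele. Let $f_{\C{L}}$ be its $\tau_R$-vector. The twists $\zeta^{\deg}f_{\C{L}}$ with $\zeta^n=1$ lie in pairwise non-isomorphic representations, so they are linearly independent. Hence the restrictions of the $f_{\C{L}}$ to degrees congruent to $1$ modulo $n$ are independent. By invariance under the idele, so are their restrictions to degree $1$. These are supported over $\C{U}_0$ by \ref{E:supp}.
\end{proof}

\subsection{Reduction to unipotent elements}

Restriction to $S$ is injective on each \'etale subalgebra $B\subset\End E$, because an idempotent has constant rank. We write $\Aut_BE$ for the centralizer of $B$ in $\Aut E$, and put
\[
d_0:=1+(g-1)n^2+rn(n-1)/2.
\]

\begin{Prop}\label{P:key}
Let $w\in W$, let $t\in A_w$ be generic, and let $\theta$ be any character of $A_w^\times$ trivial on $k^\times$. Then for every $E$,
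\[
\sum_{B,b}\mu(B)\sum_{\gamma\in\Aut_BE}\rho_{b,\theta}(\gamma)=\ep(A_w)\,(q-1)\,q^{-d_0}\,|\{\Phi:\res\Phi\in\Omega_t\}|.
\]
Here $B$ runs over the \'etale subalgebras of $\End E$, and $b$ over the admissible homomorphisms $B\to A_w$.
\end{Prop}

\begin{proof}
Let $U(B,b)$ be the sum of $Q_b(u)$ over the unipotent $u\in\Aut_BE$, and put $U:=\sum_{B,b}\mu(B)U(B,b)$. We express both sides through $U$.

On the left, write $\gamma=\delta u$, put $B'=B[\delta]$, and apply (\ref{E:DL}). We get
\[
\sum_{B',b'}U(B',b')\sum_{\delta\in B'^\times}\theta(b'(\delta))\sum_{B\subset B',\ B[\delta]=B'}\mu(B).
\]
By Weisner's theorem (\cite[Cor. 3.9.3]{St}), the sum of $\mu(B)$ over the subalgebras $B$ whose join with a fixed subalgebra other than $k$ is $B'$ equals zero. So only $\delta\in k^\times$ contribute, and the left hand side equals $(q-1)U$.

Next, sum the identity of Theorem \ref{T:Spr} over $x=y+z\in\End E$, grouping the terms by $B'=k[y]$. Let $B\subset B'$ be different from $k$. The linear form $y\mapsto\Tr_{A_w/k}(t\,b'(y))$ is nonzero on $B$, since on a nontrivial idempotent of $B\otimes\ov{k}$ it is a proper partial sum of $t$. On $k$ this form vanishes. M\"obius inversion therefore gives
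\[
\sum_{y:\ k[y]=B'}\psi\bigl(\Tr_{A_w/k}(t\,b'(y))\bigr)=q\,\mu(B').
\]
It follows that
\[
|\End E|\cdot|\{\xi\in\Omega_t:\xi\perp\End E\}|=\ep(A_w)\,q^{1+rn(n-1)/2}\,U.
\]
By Serre duality, $\xi$ is the residue of some $\Phi$ if and only if $\xi\perp\End E$. These $\Phi$ then form a torsor under $\Hom(E,E\otimes\omega)$. By Riemann--Roch, this group has $q^{(g-1)n^2}|\End E|$ elements. So the number of $\Phi$ with $\res\Phi\in\Omega_t$ is $\ep(A_w)q^{d_0}U$.
\end{proof}

\begin{Emp}\label{E:theta}
Until \ref{E:end} we assume that $q$ is large, and that $R$ is solvable and defined over $k$. Divide the identity of Proposition \ref{P:key} by $|\Aut E|$, and sum over the bundles of degree $1$. The right hand side becomes $\ep(A_w)q^{-d_0}|M_t(k)|$. Thus $h(w):=|M_t(k)|$ is the same for all generic $t\in A_w$. Put
\[
\Theta(R):=\frac{q^{-d_0}}{|W_R|}\sum_{w\in W_R}\sgn(w)\,h(w).
\]
Averaging over $W_R$, we obtain
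\begin{equation}\label{E:sum}
\Theta(R)=\sum_{E}\frac1{|\Aut E|}\sum_{B\subset\End E}\mu(B)\sum_{\gamma\in\Aut_BE}\tau^B(\gamma),
\end{equation}
where
\[
\tau^B:=\frac{\ep(A_1)}{|W_R|}\sum_{w\in W_R}\ \sum_{b:B\to A_w}\rho_{b,\theta_w}.
\]
By \ref{E:supp}, each $E\notin\C{U}_0$ contributes zero. Formula (\ref{E:sum}) remains true if every $\theta_w$ is replaced by the trivial character.
\end{Emp}

\begin{Emp}\label{E:split}
Let us describe $\tau^B$. Put $Z=\Hom(B,\ov{k})$. Then $E\otimes\ov{k}=\bigoplus_{y\in Z}E_y$, where $E_y$ is defined over the field $k_y=y(B)$. The group $\Aut_BE$ is the product of the $\Aut E_y$ over representatives $y$ of the $\ph$-orbits.

A {\em splitting} is a $\ph$-invariant array of non-negative integers $n_{c,y}$, indexed by the columns $c$ of $\Sigma$ and by $y\in Z$, such that
\[
\sum_yn_{c,y}=|c|\ \text{ for all }c,\qquad \sum_{c\text{ over }s}n_{c,y}=\rk E_y\ \text{ for all }s,y.
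\]
A splitting defines a datum $R_y$ over $k_y$. Its diagram at $(s,\chi)$ has column lengths $n_{c,y}$, where $c$ runs over the columns of $\la_{s,\chi}$. Sorting these lengths can only increase their partial sums, so $\bigoplus_{y\in Z}R_y\le R$.
\end{Emp}

\begin{Lem}\label{L:split}
The character $\tau^B$ is a sum, over all splittings, of the characters $\pm\boxtimes_y\tau_{R_y}$. Here $y$ runs over representatives of the $\ph$-orbits in $Z$.
\end{Lem}

\begin{proof}
A homomorphism $b:B\to A_w$ is a map $\eta:\Sigma\to Z$ with $\eta w\ph=\ph\eta$. The $W_R$-orbit of $\eta$ is determined by the numbers $n_{c,y}=|c\cap\eta^{-1}(y)|$. A map $\eta$ comes from an admissible $b$ for some $w\in W_R$ exactly when these numbers form a splitting. The possible $w$ then form a coset of the stabilizer of $\eta$, which is $\prod_{y\in Z}W_{R_y}$. So, up to sign, the orbit of $\eta$ contributes the average of $\rho_{b,\theta_w}$ over this coset. If $k_y=k_f$, then the restriction of $(w\ph)^f$ to $\eta^{-1}(y)$ runs uniformly over $W_{R_y}\ph^f$, independently for different orbits. Now compare with Notation \ref{N:tau}.
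\end{proof}

\begin{Prop}\label{P:comp}
We have $N(R)=\Theta(R)+O(|\partial(R)^\ph|)$.
\end{Prop}

\begin{proof}
The terms of (\ref{E:sum}) with $E\in\C{U}_0$ and $B=k$ add up to $D_R(\C{U}_0)$. By Proposition \ref{P:spec}, this is $N(R)+O(|\partial(R)^\ph|)$.

For the other terms, fix the isomorphism class of $B\neq k$, the ranks and degrees of the $E_y$, and a splitting. There are boundedly many choices, because the slopes of $E_y$ are among those of $E\in\C{U}_0$. The $\Aut E$-orbits of embeddings $B\to\End E$ correspond to isomorphism classes of families $(E_y)$. So by Lemma \ref{L:split}, the contribution of our choice is $O(\prod_yD_{R_y}(\C{U}_y))$ for bounded sets $\C{U}_y$ of bundles on $X\otimes k_y$.

By Proposition \ref{P:spec} a) over $k_y$, this is at most a bounded multiple of the number of Frobenius-equivariant families $(\C{L}_y)_{y\in Z}$ with $\C{L}_y\in\Ss(R_y)$. Such a family gives an element $\bigoplus_y\C{L}_y$ of $\Ss(R)^\ph$, which is reducible since $|Z|\ge2$. Each element arises from a bounded number of families.
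\end{proof}

\subsection{Comparison with the split case}

\begin{Lem}\label{L:indec}
Suppose that $\ph$ acts trivially on $\Sigma$. Then $\Theta(R)$ is the number of absolutely indecomposable parabolic bundles of type $R$ and degree $1$.
\end{Lem}

\begin{proof}
Use (\ref{E:sum}) with trivial characters. The average attached to a splitting in the proof of Lemma \ref{L:split} is now the permutation character of $G_B$ on the $B$-stable flags with graded dimensions $n_{c,y}$. So $\tau^B$ is the permutation character on all $B$-stable flags of type $R$. Therefore
\[
\Theta(R)=\sum_{\C{E}}\frac1{|\Aut\C{E}|}\sum_{B\subset\End\C{E}}\mu(B)\,|\Aut_B\C{E}|,
\]
where $\C{E}$ runs over the parabolic bundles of type $R$ and degree $1$.

For a connected linear group $H$ over $k$, Lang's theorem gives $|H(k)|=\sum_T|Z_H(T)(k)|$, where $T$ runs over the maximal tori defined over $k$. Indeed, the rational classes of such tori correspond to the Frobenius-twisted classes in the Weyl group, and the inverse orders of their twisted centralizers add up to one.

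Apply this to the algebraic group $\Aut_B\C{E}$, which is connected because it is the unit group of an algebra. Each maximal torus $T$ of $\Aut\C{E}$ is the unit group of an \'etale subalgebra $B_T$. The maximal tori of $\Aut_B\C{E}$ are those with $B\subset B_T$. So the inner sum above equals
\[
\sum_T|\Aut_{B_T}\C{E}|\sum_{B\subset B_T}\mu(B).
\]
This vanishes unless $B_T=k$, that is, unless $\C{E}$ is absolutely indecomposable. In that case it equals $|\Aut\C{E}|$.
\end{proof}

We write $h_m(w)$ and $\Theta_m(R)$ for the quantities of \ref{E:theta} over $k_m$.

\begin{Prop}\label{P:coh}
There are vector spaces $H_j$ of dimension $b_j(R)$, with operators $\ph_j$ whose eigenvalues have absolute value $q^{d(R)-j/2}$, such that
\[
\Theta_m(R)=\sum_j(-1)^j\Tr(\ph_j^m,H_j)\qquad\text{for all }m\ge1.
\]
\end{Prop}

\begin{proof}
Give $\ft$ the $k$-structure defined by $A_1$. Over the image of the generic locus, $\ft\to\fc$ is a geometrically connected \'etale covering with geometric Galois group $W$. Choose a dense open subset $\fc'$ of this image on which all the sheaves $R^ip_!\ov{\B{Q}}_\ell$ are lisse. Let $\ft'$ be its preimage. By Lemma \ref{L:pure}, the $i$-th sheaf is pure of weight $i$.

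For $t\in\ft'(k_m)$ and $e\ge1$, the number $|M_t(k_{me})|=h_{me}(1)$ does not depend on $t$. By purity, neither does the characteristic polynomial of Frobenius on each $H^i_c(M_t)$. By Chebotarev's theorem, the geometric fundamental group of $\ft'$ acts trivially on the semisimplification of $R^ip_!\ov{\B{Q}}_\ell$.

The dual of this semisimplification is thus a representation $\C{H}^i$ of $W\rtimes\ph^{\B{Z}}$. The eigenvalues of $\ph$ on it have absolute value $q^{i/2}$, and
\begin{equation}\label{E:trace}
h_m(w)=\sum_i(-1)^i\Tr(w\ph^m,\C{H}^i)
\end{equation}
whenever the algebra $A_w$, formed over $k_m$, meets $\ft'$. This holds for all but finitely many $m$. For any other $m$, pick a generic $t$ in that algebra. The two functions $|M_t(k_{me})|$ and $\sum_i(-1)^i\Tr((w\ph^m)^e,\C{H}^i)$ of $e$ are finite combinations of exponentials, and they agree for almost all $e$. So they agree for $e=1$, and (\ref{E:trace}) holds for every $m$.

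Let $\C{H}^i_R\subset\C{H}^i$ be the subspace on which $W_R$ acts by the sign character. It is preserved by $\ph$, and
\[
\Theta_m(R)=q^{-md_0}\sum_i(-1)^i\Tr(\ph^m,\C{H}^i_R).
\]
If $\ph^m$ acts trivially on $\Sigma$, then $\Theta_m(R)=P(q^m,\alpha_1^m,\dots,\alpha_g^m)$ by Lemma \ref{L:indec} and Theorem \ref{T:Mel} $(i)$. Comparing the absolute values of the exponentials in these two expressions, we get
\[
\sum_i(-1)^i\dim\C{H}^i_R\;u^{i-2d_0}=P(u^2,u,\dots,u).
\]
By Theorem \ref{T:Mel} $(ii)$, we can take $H_j=\C{H}_R^{2d_0+2d(R)-j}$ and $\ph_j=q^{-d_0}\ph$.
\end{proof}

\subsection{End of the proof}

\begin{Emp}\label{E:end}
Fix $g$ and $r$. We argue by induction on $n$, and for fixed $n$ by induction on $d=d(R)$, treating all finite fields at once. The number of steps is bounded.

An element of $\partial(R)^\ph$ is a sum of Frobenius orbits, of lengths $f_i$, of local systems $\C{L}_i\in\Irr(R_i)$. Each $R_i$ is solvable, is defined over $k_{f_i}$, and precedes $R$ in the induction. Its eigenvalues are among those of $R$. So there are boundedly many possibilities for the family $(f_i,R_i)$. Each of them accounts for $O(\prod_iq^{f_id(R_i)})$ elements by induction. Since $\sum_if_id(R_i)\le d-1$ by Lemma \ref{L:ineq} b), we obtain
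\[
|\partial(R)^\ph|=O(q^{d-1}).
\]
The same argument applies over each $k_m$.

Suppose that $q$ is large. The numbers $b_j(R)$ are bounded, and $b_0(R)=1$ by Lemma \ref{L:ineq} a). Hence Propositions \ref{P:comp} and \ref{P:coh} give a number $\zeta$ with $|\zeta|=1$ such that
\[
N_m(R)=\zeta^mq^{md}+O(q^{m(d-1/2)})\qquad\text{for all }m\ge1.
\]
If $\zeta\neq1$, then $\operatorname{Re}\zeta^m\le-1/2$ for infinitely many $m$, which contradicts $N_m(R)\ge0$. So $\zeta=1$, and the case $m=1$ is the required estimate. For $g=0$, Theorem \ref{T:Mel} $(ii)$ shows that $b_1(R)=0$, so the error is $O(q^{d-1})$.

Finally, if $q$ is not large, choose a bounded $m$ for which $q^m$ is large. Then $N(R)\le N_m(R)=O(1)$, and it suffices to increase $C$. \qed
\end{Emp}

\begin{Rem}
If $R$ is semisimple and in general position, then $\partial(R)$ is empty. For large $q$, Propositions \ref{P:comp} and \ref{P:coh} then compute $N_m(R)$ exactly, without assuming that $R$ is split or regular.
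\end{Rem}

\appendix
\section{}

We prove the assertion used in Proposition \ref{P:spec}: {\em if $\C{U}$ is bounded, then $\dim\C{A}_\pi$ is bounded.} By Lemma \ref{L:type}, we may assume that each $\pi_i$ is unramified outside $S$ and has depth zero at $S$.

Call a Laurent polynomial {\em short} if its exponents are bounded. Call an operator-valued meromorphic function {\em controlled} if its product with some nonzero short scalar polynomial is short. Degree bounds of this kind for intertwining operators over $p$-adic fields are studied in \cite{FLM}. In depth zero there is a direct argument.

{\bf Step 1.} Let $v\in S$, and let $\sigma_1,\sigma_2$ be irreducible representations of $GL_{n_1}(F_v)$ and $GL_{n_2}(F_v)$, where $n_1+n_2\le n$. Realize the induced representations $I(x)=(\sigma_1\otimes x^{\val\det})\times\sigma_2$ on one space of functions on the maximal compact subgroup. We claim that the standard intertwining operator is controlled on the vectors fixed by the first congruence subgroup $K^+$.

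Let $LN$ be the standard parabolic subgroup of type $(n_2,n_1)$, and $w$ the permutation exchanging the two blocks. Put $J=N(\C{O}_v)K^+$. As $K^+$ is normal in the maximal compact subgroup, it suffices to show that the map $\Lambda_x(f)=\int_Nf(wu)\,du$ is controlled on $I(x)^{K^+}$. Averaging over $N(\C{O}_v)$, we may restrict to $I(x)^J$.

The map $\Lambda_x$ factors through the Jacquet module, and $I(x)^J\to I(x)_N^{L\cap K^+}$ is bijective (\cite[Prop. 6.7]{MP}). Let $\nu\in L$ be a uniformizer on the first block and $1$ on the second. Its action on the Jacquet module corresponds to the operator $T$ on $I(x)^J$ given by $\nu$ followed by averaging over $J$. By the Iwasawa decomposition, $T$ is a polynomial in $x$ of degree at most $n$.

Now apply the geometric lemma (\cite[2.12]{BZ}). The open Bruhat cell gives a submodule of $I(x)_N$ on which $\nu$ acts by a constant $c_0\neq0$. The quotient has bounded length, and $\nu$ acts on its composition factors by scalars $c_ix^{e_i}$ with $1\le e_i\le n$. Put $\Delta(y)=\prod_i(y-c_ix^{e_i})$. Then $\Delta(T)$ maps $I(x)^J$ into the preimage of this submodule.

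This preimage consists of the $J$-fixed functions supported on the $N(\C{O}_v)$-orbit of $w$ in the flag variety. Indeed, these functions already map onto the $(L\cap K^+)$-invariants of the submodule. For them, $\Lambda_x(f)$ is a constant multiple of $f(w)$. Hence
\[
\Delta(c_0)\,\Lambda_x(f)=\Lambda_x(\Delta(T)f)=\mathrm{const}\cdot(\Delta(T)f)(w).
\]
The right hand side is short, and $\Delta(c_0)$ is short and nonzero. This proves the claim.

{\bf Step 2.} Consider the global intertwining operator exchanging $\pi_i$ and $\pi_j$, on vectors of level $S$, as a function of $x=z_j/z_i$. Up to a constant, it is the product of the local operators at $S$ and a ratio $L^S(x)/L^S(x/q)$ of partial Rankin--Selberg $L$-functions. The local variable at $v$ is $x^{\deg v}$, and $\deg v\le r$.

By \cite{La}, $L^S$ is the $L$-function of a tame lisse sheaf of rank $n_in_j$ on $X\smallsetminus S$. Its numerator and denominator have bounded degrees by the Grothendieck--Ogg--Shafarevich formula. So this operator is controlled.

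For a permutation $w$ of $\{1,\dots,a\}$, the intertwining operator $\C{M}(w,z)$ is a product of operators induced from these, one for each inversion of $w$. Hence there is a nonzero short polynomial $D(z)$ in the ratios $z_j/z_i$ such that every $D(z)\C{M}(w,z)$ is short on vectors of level $S$.

{\bf Step 3.} Let $f\in\Hom_K(\tau_R,I(\pi))$. The singularities of a cuspidal Eisenstein series are those of its constant terms (\cite[I.4.10 and IV.1.9]{MW}). So $D(z)\Eis(f,z)$ is holomorphic on $(\B{C}^\times)^a$. Restrict it to the preimage of $\C{U}$, and expand it as $\sum_ef_e\,z_1^{e_1}\cdots z_a^{e_a}$ with $f_e\in\C{A}$. If $f_e\neq0$, then $\sum_ie_i$ is the common degree of the bundles in $\C{U}$.

Fix $i$, and choose $w$ which moves $i$ to the first place. The functional equation (\cite[IV.1.10]{MW}) gives
\[
D(z)\Eis(f,z)=\Eis\bigl(D(z)\C{M}(w,z)f,\,wz\bigr).
\]
In its domain of convergence, the series on the right at a bundle $E$ is a sum over flags of subbundles of $E$. In each term, the exponent of $z_i$ differs by a bounded amount from the degree of the first subbundle. For $E\in\C{U}$ this degree is bounded above.

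By the uniqueness of Laurent expansions, $f_e=0$ unless every $e_i$ is bounded above. Since $\sum_ie_i$ is fixed and bounded, only boundedly many $f_e$ are nonzero. These coefficients span $\C{A}_\pi$ as $f$ runs over a basis of $\Hom_K(\tau_R,I(\pi))$, and the latter space has bounded dimension by Lemma \ref{L:type}. \qed

\end{document}
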